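\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\fk}[1]{\mathfrak{#1}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\Kt}{\widetilde{K}}
\newcommand{\ub}{\bar{\mathfrak{u}}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cas}{Cas}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
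\numberwithin{equation}{section}

\begin{document}

\title[Dirac cohomology of irreducible representations]{Dirac cohomology of irreducible representations of real reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The subject of this paper is the computation of the Dirac cohomology of an arbitrary irreducible representation of a real reductive group. Barbasch and Pand\v zi\'c \cite{BP} carried this out for the special unipotent representations of $Sp(2n,\bR)$ and $U(p,q)$. We give a formula valid for every irreducible module, unitary or not, and a closed formula for cohomologically induced modules.

We first fix notation and recall what is known.

Let $G$ be a connected real reductive group whose derived group has finite center. It need not be linear. Let $\theta$ be a Cartan involution, $K$ the corresponding maximal compact subgroup, and $\fk g=\fk k\oplus\fk s$ the complexified Cartan decomposition. Fix an invariant form $B$ for which this sum is orthogonal, and which is negative definite on the real points of $\fk k$ and positive definite on those of $\fk s$. Let $T$ be a maximal torus of $K$, and $\fk h=\fk t\oplus\fk a$ the fundamental Cartan subalgebra. We extend elements of $\fk t^*$ by zero on $\fk a$. Choose positive roots for $(\fk k,\fk t)$, with half sum $\rho_{\fk k}$, and write $E_\tau$ for the irreducible module of highest weight $\tau$ of the spin double cover $\Kt$.

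Let $Spin$ be a spin module for the Clifford algebra $C(\fk s)$, and let $Z_a$ be an orthonormal basis of $\fk s$. For a $(\fk g,K)$-module $X$, Parthasarathy's operator $D=\sum Z_a\otimes Z_a$ acts on $X\otimes Spin$. Vogan's \textit{Dirac cohomology} is the $\Kt$-module
\[
H_D(X)=\Ker D/(\Ker D\cap\im D).
\]
Its possible constituents are restricted by a theorem of Huang and Pand\v zi\'c.

\begin{theorem}\label{t:hp} \cite{HP}
If $X$ has an infinitesimal character and $E_\tau$ occurs in $H_D(X)$, then that infinitesimal character is $\tau+\rho_{\fk k}$.
\end{theorem}

So the problem is to find the multiplicity $[H_D(X):E_\tau]$ when $X$ has infinitesimal character $\La=\tau+\rho_{\fk k}$.

For unitary $X$ this is the multiplicity of $E_\tau$ in $X\otimes Spin$, and in \cite{BP} it is extracted from an explicit list of $K$-types. The answer is also known for the modules $A_{\fk q}(\lambda)$ in the good range \cite{HKP}, and for modules induced from unitary modules in the weakly good range \cite{DH}. Dirac cohomology has been identified with nilpotent Lie algebra cohomology for unitary modules of Hermitian groups \cite{HPR}, and for simple highest weight modules \cite{HX}.

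Beyond such families, the general results concern the \textit{Dirac index}, the difference of the even and odd parts of $H_D$; see \cite{MPV,BPT}. In particular, Dong and Wong extended \cite{BP} by computing the index in the weakly fair range for $U(p,q)$, $Sp(2n,\bR)$ and $SO^*(2n)$ \cite{DW1,DW2}. In equal rank and for regular $\La$, Kazhdan--Lusztig parity shows that the index determines the cohomology; see \cite{H}. For singular $\La$ this fails even for unitary modules \cite{DDY}.

\medskip
We now describe the results. Let $\fk h\oplus\fk n$ be a $\theta$-stable Borel subalgebra for which $\La$ is antidominant. Theorem \ref{t:main} states that for every irreducible $X$ with infinitesimal character $\La$,
\begin{equation}\label{e:intro1}
[H_D(X):E_\tau]=2^{[\dim\fk a/2]}\sum_j\dim H_j(\fk n,X)_{\La+\rho(\fk n)}.
\end{equation}
For linear $G$ the right side can be evaluated. If $\La$ is orthogonal to $r$ positive roots, there are $2^r$ tempered limits of fundamental series $I_\ep$ with parameter $\La$. Let $M(I_\ep,X)$ be the coefficient of $I_\ep$ in the character formula of $X$. Then
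\begin{equation}\label{e:intro2}
[H_D(X):E_\tau]=2^{[\dim\fk a/2]}\sum_{\ep}|M(I_\ep,X)|.
\end{equation}
This is proved in Theorem \ref{t:klv}, which also writes the sum in terms of Kazhdan--Lusztig--Vogan polynomials. In equal rank, the index is given by the same sum with signs.

The second result is Theorem \ref{t:ind}. It computes the Dirac cohomology of a cohomologically induced module from that of the inducing module, assuming only that the derived functors vanish outside one degree. This covers all weakly fair $A_{\fk q}(\lambda)$ of all groups. For $U(p,q)$ the multiplicities turn out to be products of binomial coefficients (Theorem \ref{t:upq}), and the case of two nested blocks is the formula of \cite{BP}. For $Sp(2n,\bR)$ we obtain the Dirac cohomology of the modules induced from the unipotent representations of \cite{BP} (Theorem \ref{t:sp}).

To prove \eqref{e:intro1}, we replace $X$ by a complex of modules over the centralizer of $\La$, which is a product of copies of $\fk{sl}(2)$ up to its center. The complex is equivariant in the sense of \cite{BL}, and this extra structure makes it possible to recover $H_D(X)$ from it. We then split the complex by the contraction argument for purity, as in \cite{Sp,BB2,Br}. The semisimplicity of $\fk u$-homology obtained on the way belongs to Vogan's Kazhdan--Lusztig theory \cite{V1,V2}. The proof of Theorem \ref{t:ind} uses no geometry.

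We do not decide which irreducible modules are unitary, so the classification of unitary representations with nonzero Dirac cohomology is not settled here. For nonlinear groups we prove \eqref{e:intro1} and Theorem \ref{t:ind}, but not \eqref{e:intro2}.

\section{The $\fk u$-homology of irreducible representations}\label{s:hom}

\subsection{}\label{ss:levi}
In this section and the next, $\La=\tau+\rho_{\fk k}$ is fixed, and $X$ is an irreducible $(\fk g,K)$-module with infinitesimal character $\La$. Let $\fk q=\fk l\oplus\fk u$ be the $\theta$-stable parabolic subalgebra in which the roots of $\fk l$ satisfy $\langle\La,\alpha\rangle=0$ and those of $\fk u$ satisfy $\langle\La,\alpha\rangle<0$. Let $W$ and $W_{\fk l}$ be the Weyl groups of $\fk g$ and $\fk l$.

\begin{lemma}
The roots of $\fk l$ are noncompact imaginary. The algebra $\fk l$ is the sum of its center and of copies of $\fk{sl}(2)$. The center contains $\fk a$, and $\fk l\cap\fk k=\fk t$.
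\end{lemma}

\begin{proof}
There are no real roots on $\fk h$. A complex or compact imaginary root restricts to a root of $\fk k$, so it is not orthogonal to $\La$. If the sum of two noncompact imaginary roots is a root, it is compact. Hence no sum of two roots of $\fk l$ is a root.
\end{proof}

Let $\alpha_1,\dots,\alpha_r$ be a choice of positive roots for $\fk l$, with half sum $\rho_{\fk l}$. Put $\fk n=\fk u\oplus\sum\fk g_{\alpha_i}$ and $\rho=\rho(\fk n)\in\fk t^*$. We replace $T$ by a finite cover, so that $\La$ and all half sums of roots give characters of $T$.

For $\ep\in\{\pm1\}^r$, let $\delta_\ep$ be the simple $(\fk l,T)$-module with infinitesimal character $\La$ and weights
\[
\La+\sum_i\ep_i(k_i+\tfrac12)\alpha_i,\qquad k_i=0,1,2,\dots
\]
It is a product of limits of discrete series of $\fk{sl}(2)$. A simple weight module of $\fk{sl}(2)$ is determined by its infinitesimal character and one of its weights. This gives the following lemma.

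\begin{lemma}\label{l:delta}
Let $Z$ be a simple $(\fk l,T)$-module with infinitesimal character $\La$. The weight spaces of $Z$ for the weights $\La+\frac12\sum\pm\alpha_i$ have total dimension $1$ if $Z$ is one of the $\delta_\ep$, and $0$ otherwise.
\end{lemma}

\subsection{}
For a $\fk g$-module $Y$, put
\[
\cH_j(Y)=H_j(\fk u,Y)\otimes\bC_{-\rho(\fk u)}.
\]
A subscript $[\mu]$ will denote the summand with generalized infinitesimal character $\mu$. By the Casselman--Osborne lemma, if $Y$ has infinitesimal character $\mu$, then $\cH_j(Y)$ is a module over $Z(\fk l)/(\Ker\chi_\mu)Z(\fk l)$. It is therefore the sum of the $\cH_j(Y)_{[w\mu]}$, $w\in W_{\fk l}\backslash W$. If $\mu$ is regular this algebra is reduced, and each summand has a true infinitesimal character.

The weight $\La'=\La-2\rho$ is regular and antidominant. Let $F$ be the irreducible finite dimensional module with highest weight $2\rho$, and define the translation functors
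\[
\psi Y=(Y\otimes F)_{[\La]},\qquad \psi_{\fk l}Z=(Z\otimes F^{\fk u})_{[\La]}.
\]
They are exact. They take modules with infinitesimal character $\La'$ to modules with infinitesimal character $\La$, and simple Harish-Chandra modules to simple modules or zero. Moreover $X=\psi X'$ for an irreducible $(\fk g,K)$-module $X'$ with infinitesimal character $\La'$. See \cite[Chapter VII]{KV}. We include the proof of the following standard fact.

\begin{lemma}\label{l:trans}
If $Y$ has infinitesimal character $\La'$, there is a natural isomorphism
$\cH_j(\psi Y)_{[\La]}\cong\psi_{\fk l}\big(\cH_j(Y)_{[\La']}\big)$.
If $\cH_j(Y)=0$ for all $j>0$, the same is true for $\psi Y$.
\end{lemma}

\begin{proof}
Filter $F$ by $\fk q$-submodules, starting with $F^{\fk u}$, so that $\fk u$ acts trivially on the quotients $F_k$. Then $\cH_j(Y\otimes F_k)=\cH_j(Y)\otimes F_k$, which proves the second claim. The infinitesimal characters in this module have the form $w\La'+\nu$, with $\nu$ a weight of $F_k$. Suppose $w\La'+\nu=\La$. As $\La$ is antidominant,
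\[
\|\La'\|^2=\|\La\|^2-2\langle\La,\nu\rangle+\|\nu\|^2\le\|\La\|^2-2\langle\La,2\rho\rangle+\|2\rho\|^2=\|\La'\|^2 .
\]
So $\langle\La,\nu\rangle=\langle\La,2\rho\rangle$ and $\|\nu\|=\|2\rho\|$. Thus $F_k=F^{\fk u}$, $\nu\in W_{\fk l}(2\rho)$ and $w\La'\in W_{\fk l}\La'$. The long exact sequences now give $\cH_j(Y\otimes F)_{[\La]}\cong\psi_{\fk l}(\cH_j(Y)_{[\La']})$. By the Casselman--Osborne lemma, only the summand $\psi Y$ contributes to the left side.
\end{proof}

\subsection{}
We recall the notion of an equivariant complex, called an $h$-complex in \cite{BL}. A \textit{weak module} is a $\fk g$-module $Y=\bigoplus Y^\mu$, graded by the characters of $T$ compatibly with the adjoint grading of $\fk g$. For $H\in\fk t$, let $\omega(H)$ act on $Y^\mu$ as $\mu(H)-H$. This operator commutes with $\fk g$. The $(\fk g,T)$-modules are the weak modules with $\omega=0$.

\begin{definition}
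An equivariant complex is a complex $(Y_n,d)_{n\ge n_0}$ of weak modules, with $d$ of degree $-1$, together with anticommuting morphisms $i_H:Y_n\to Y_{n+1}$, linear in $H\in\fk t$, such that
\[
d\,i_H+i_H\,d=\omega(H).
\]
Morphisms of equivariant complexes are required to commute with the $i_H$.
\end{definition}

The same definition applies to $\fk l$ and to $\cD$-modules. The homology of an equivariant complex has $\omega=0$.

Let $U'$ be the quotient of $U(\fk g)$ with infinitesimal character $\La'$. The free $U'$-module on one generator of weight $\mu$ is a weak module. The Koszul complex of the operators $\omega(H)$ on it is an equivariant complex, with $i_H$ given by exterior multiplication. Morphisms from its shifts to an equivariant complex $Y$ of $U'$-modules correspond to cycles of weight $\mu$ in $Y$. Killing homology degree by degree with mapping cones, we obtain a quasi-isomorphism
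\[
P'\longrightarrow X'
\]
from an equivariant complex of free $U'$-modules.

Note that $H_j(\fk u,U')=0$ for $j>0$. Indeed, $U(\fk g)$ is free over $U(\fk u)$ and over $Z(\fk g)$. So these groups are the Koszul homology of generators of $\Ker\chi_{\La'}$ acting on $U(\fk g)/\fk uU(\fk g)=U(\fk l)\otimes U(\ub)$. This module is free over $Z(\fk l)$, hence over $Z(\fk g)$.

Now put
\begin{equation}\label{e:C}
C'=\cH_0(P')_{[\La']},\qquad P=\psi P',\qquad C=\cH_0(P)_{[\La]}\cong\psi_{\fk l}C'.
\end{equation}
By Lemma \ref{l:trans}, $P$ is an equivariant resolution of $X$ whose terms have no higher $\fk u$-homology. The equivariant complexes $C'$ and $C$ consist of $\fk l$-modules with infinitesimal characters $\La'$ and $\La$. Their homology modules are $\cH_j(X')_{[\La']}$ and $\cH_j(X)_{[\La]}$.

\subsection{}\label{ss:geom}
Let $\cB$ be the flag variety of $\fk g$. Let $i:\cB_{\fk l}\to\cB$ be the inclusion of the variety of Borel subalgebras contained in $\fk q$; thus $\cB_{\fk l}\cong(\mathbb P^1)^r$. Let $\cD$ be the sheaf of twisted differential operators attached to $\La'$, normalized so that the fiber at $\fk h\oplus\fk n$ of the localization of $Y$ is $H_0(\fk n,Y)_{\La'+\rho}$. Let $\cD_{\fk l}$ be the induced sheaf on $\cB_{\fk l}$. Localization is an equivalence from $U'$-modules to $\cD$-modules \cite{BB1}. In the same way, localization of $Z\otimes\bC_{\rho(\fk u)}$ is an equivalence from $\fk l$-modules $Z$ with infinitesimal character $\La'$ to $\cD_{\fk l}$-modules. Both equivalences extend to equivariant complexes. Let $\cM$ be the localization of $X'$.

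Let $\bar U$ be the unipotent group with Lie algebra $\ub$. The set $\cB^\circ=\bar U\cB_{\fk l}\cong\bar U\times\cB_{\fk l}$ is open in $\cB$, and on it $\cD=\cD_{\bar U}\boxtimes\cD_{\fk l}$. Hence the natural map
\[
\cH_0(U')_{[\La']}\otimes\bC_{\rho(\fk u)}\longrightarrow\Gamma(\cB_{\fk l},i^*\cD)
\]
is an isomorphism: both sides equal $\Gamma(\cD_{\fk l})\otimes U(\ub)$. Since the terms of $P'$ are free, we conclude that
\begin{equation}\label{e:loc}
\text{the localization of $C'$ is the equivariant complex $Li^*\cM$.}
\end{equation}

We need three results from the literature.
\begin{enumerate}
\item Let $V$ be a smooth $T_\bC$-variety, $E=(\bC^N\setminus0)^{\dim T}$ and $V_E=(V\times E)/T_\bC$. Pulling back to $V\times E$ and descending takes an equivariant complex $\mathcal N$ of $\cD_V$-modules, with bounded homology, to a complex $\mathcal N_E$ of $\cD$-modules on $V_E$. This commutes with derived inverse images. It identifies the bounded derived category of equivariant complexes with the geometric equivariant derived category. In particular, it is fully faithful on objects with homology in a given finite interval once $N$ is large \cite[\S2]{BL}.
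\item Let $p$ be a vector bundle with zero section $i$, and let $\bC^\times$ act linearly on its fibers with positive weights. Then $i^!\mathcal F\to p_!\mathcal F$ is an isomorphism for every $\bC^\times$-equivariant constructible complex $\mathcal F$ \cite{Sp,Br}.
\item For mixed Hodge modules, $p_!$ does not raise weights and $i^!$ does not lower them. A pure complex is the direct sum of its shifted cohomology objects, and these are semisimple \cite[\S4.5]{Sa}.
\end{enumerate}

\begin{proposition}\label{p:split}
The modules $\cH_j(X')_{[\La']}$ and $\cH_j(X)_{[\La]}$ are semisimple of finite length. The complex $C'$ is joined to $\bigoplus_j\cH_j(X')_{[\La']}[j]$ by a chain of quasi-isomorphisms of equivariant complexes with infinitesimal character $\La'$. The same holds for $C$ and $\bigoplus_j\cH_j(X)_{[\La]}[j]$, with infinitesimal character $\La$.
\end{proposition}

\begin{proof}
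The statements for $X$ follow from those for $X'$ by applying $\psi_{\fk l}$.

The weight $\La'+\rho$ is integral for $\fk l$ and gives a character of $T$. It therefore defines a $T$-equivariant line bundle on $\cB^\circ$, by which we identify $\cD$ and $\cD_{\fk l}$ with sheaves of ordinary differential operators.

The module $\cM$ is the minimal extension of an irreducible equivariant connection on a $K_\bC$-orbit, and it is regular holonomic \cite{BB2}. The connection has finite monodromy. Indeed, $\La'$ is rational, so on the base affine space the connection becomes an equivariant local system on a homogeneous space for the product of $K_\bC$ and a finite cover of the Cartan torus. It follows that $\cM_E$ on $\cB^\circ_E$ is zero or corresponds to the intersection complex of a local system with finite monodromy. So it underlies a pure complex Hodge module.

The projection $p:\cB^\circ_E\to(\cB_{\fk l})_E$ is a vector bundle with fiber $\ub$ and zero section $i$. A positive multiple of the sum of the coroots of $\ub$ is a cocharacter of $T_\bC$. It acts trivially on $\cB_{\fk l}$ and with positive weights on $\ub$. Letting it act on the first factor of $\cB^\circ\times E$, we get an action of $\bC^\times$ as in (2), for which $\cM_E$ is equivariant. Thus $i^!\cM_E\cong p_!\cM_E$. By (3) this complex is pure, and so it is a finite sum of shifts of simple modules.

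Up to a shift, $i^!\cM_E$ is $(Li^*\cM)_E$. Taking $N$ large and using (1), we see that $Li^*\cM$ is a finite sum of shifts of simple modules in the derived category of equivariant complexes. Now apply \eqref{e:loc}.
\end{proof}

The numbers which will govern Dirac cohomology are
\begin{equation}\label{e:m}
m_\ep(X)=\sum_j\,[\cH_j(X)_{[\La]}:\delta_\ep].
\end{equation}

\section{Dirac cohomology in the irreducible case}\label{s:irr}

\subsection{}\label{ss:cubic}
We will use Kostant's cubic Dirac operator. Let $\fk r\subset\fk g$ be a reductive subalgebra on which $B$ is nondegenerate. Let $Z_a$ be an orthonormal basis of $\fk r^\perp$, with $Z_a^2=-1$ in $C(\fk r^\perp)$. Let $S(\fk g,\fk r)$ be an irreducible $\bZ_2$-graded $C(\fk r^\perp)$-module. Put
\[
D(\fk g,\fk r)=\sum_aZ_a\otimes Z_a+1\otimes v,\qquad v=\tfrac12\sum_{a<b<c}B([Z_a,Z_b],Z_c)Z_aZ_bZ_c .
\]
Tensor products are graded, and $\Delta$ denotes the diagonal action. The following facts are in \cite{Ko,HPR}.
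\begin{itemize}
\item[(D1)] $D(\fk g,\fk r)^2=-(\Cas_{\fk g}+\|\rho_{\fk g}\|^2)+(\Delta(\Cas_{\fk r})+\|\rho_{\fk r}\|^2)$.
\item[(D2)] If $\fk r\subset\fk r'\subset\fk g$, then $D(\fk g,\fk r)=D(\fk g,\fk r')+D_\Delta(\fk r',\fk r)$, and the two summands anticommute.
\item[(D3)] If $\fk l\oplus\fk u$ is parabolic, then $S(\fk g,\fk l)=\ext\fk u\otimes\bC_{-\rho(\fk u)}$ and $D(\fk g,\fk l)=\partial_{\fk u}+d_{\ub}$. Here $\partial_{\fk u}$ and $d_{\ub}$ are nonzero multiples of the differentials for $\fk u$-homology and $\ub$-cohomology.
\item[(D4)] If $\fk t\subset\fk m\subset\fk k$, the kernel of $D(\fk k,\fk m)^2$ on $E_\tau\otimes S(\fk k,\fk m)$ is the sum of the irreducible $\fk m$-modules $E^{\fk m}_{w(\tau+\rho_{\fk k})-\rho_{\fk m}}$. The sum is over the $w\in W_{\fk k}$ with $w(\tau+\rho_{\fk k})$ dominant for $\fk m$, and each occurs once. The operator $D(\fk k,\fk m)$ vanishes on this kernel.
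\end{itemize}

Put $e=1$ if $\dim\fk a$ is even and $e=2$ if it is odd. The graded spin module $S_{\fk a}$ of $\fk a$ has dimension $e\,2^{[\dim\fk a/2]}$. The module $S(\fk g,\fk k)$ is a sum of $e$ spin modules, and these differ only by the sign of the Clifford action. So for $X$ with infinitesimal character $\La$, the cohomology of $D$ on $\Hom_{\fk k}(E_\tau,X\otimes S(\fk g,\fk k))$ has dimension $e\,[H_D(X):E_\tau]$.

Our differentials will not be homogeneous. We compare them by means of the next lemma.

\begin{lemma}\label{l:pert}
Let $A=\prod_{n\ge n_0}A_n$, and let $\bD=\sum_{j\ge-1}\bD_j$ be a finite sum with $\bD_jA_n\subset A_{n+j}$ and $\bD^2=0$.
\begin{enumerate}
\item If the homology of $\bD_{-1}$ is concentrated in one degree, then $H(A,\bD)$ is the cohomology of the operator induced on it by $\bD_0$.
\item A degree preserving map between two such spaces which commutes with $\bD$, and is a quasi-isomorphism for $\bD_{-1}$, is a quasi-isomorphism for $\bD$.
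\end{enumerate}
\end{lemma}

\begin{proof}
Choose a deformation retraction of $(A,\bD_{-1})$ onto its homology, with inclusion $\iota$, projection $\pi$ and homotopy $\sigma$ of degree $1$. Put $t=\bD-\bD_{-1}$. Since $\sigma t$ raises degrees, $1+\sigma t$ is invertible on the product. By the homological perturbation lemma \cite{Cr}, $(A,\bD)$ is homotopy equivalent to the homology of $\bD_{-1}$ with differential $\pi t(1+\sigma t)^{-1}\iota$. All terms of this differential except $\pi\bD_0\iota$ raise degrees. This proves (1). For (2), apply (1) to the mapping cone.
\end{proof}

\subsection{}
Let $Y$ be an equivariant complex of $\fk g$-modules with infinitesimal character $\La$. Put
\[
\cC_{\fk g}(Y)=\prod_n\big(Y_n\otimes S(\fk g,\fk t)\big)^\La,
\]
where the superscript refers to the grading by characters of $T$. We give $Y_n$ the parity of $n$, so that $D(\fk g,\fk t)$ anticommutes with $d$ and with the $i_H$.

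Let $H_k$ be an orthonormal basis of $\fk t$, and write $\La_k=\La(H_k)$, $\omega_k=\omega(H_k)$. On $\cC_{\fk g}(Y)$, the operator $\Delta(H_k)$ equals $\La_k-\omega_k$. So (D1) gives
\[
D(\fk g,\fk t)^2=\sum_k\big((\La_k-\omega_k)^2-\La_k^2\big)=-\sum_k\omega_k(2\La_k-\omega_k).
\]
The operator $h=\sum_k i_{H_k}(2\La_k-\omega_k)$ has square zero, anticommutes with $D(\fk g,\fk t)$, and satisfies $dh+hd=-D(\fk g,\fk t)^2$. Therefore
\[
\bD=d+D(\fk g,\fk t)+h
\]
is a differential on $\cC_{\fk g}(Y)$. We define $\cC_{\fk l}(Y)$ for complexes of $\fk l$-modules in the same way. By Lemma \ref{l:pert}(2), both functors preserve quasi-isomorphisms.

\begin{lemma}\label{l:step1}
$\dim H(\cC_{\fk g}(X))=e\,[H_D(X):E_\tau]$.
\end{lemma}

\begin{proof}
Here $\bD=D+D_\Delta(\fk k,\fk t)$, and $\cC_{\fk g}(X)$ is the direct sum of the subcomplexes
\[
\Hom_{\fk k}(E_\mu,X\otimes S(\fk g,\fk k))\otimes\big(E_\mu\otimes S(\fk k,\fk t)\big)^\La .
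\]
On such a summand, the anticommutator of $\bD$ and $D_\Delta(\fk k,\fk t)$ is the scalar $2(\|\La\|^2-\|\mu+\rho_{\fk k}\|^2)$. If this is nonzero, the summand is acyclic. If it is zero, (D4) shows that the second factor vanishes unless $\mu=\tau$. For $\mu=\tau$ it is a line on which $D(\fk k,\fk t)$ acts by zero.
\end{proof}

\begin{lemma}\label{l:step2}
With the notation \eqref{e:C}, $H(\cC_{\fk g}(X))\cong H(\cC_{\fk l}(C))$.
\end{lemma}

\begin{proof}
We may replace $X$ by $P$. By (D2) and (D3),
\begin{gather*}
P\otimes S(\fk g,\fk t)=P\otimes\ext\fk u\otimes\bC_{-\rho(\fk u)}\otimes S(\fk l,\fk t),\\
\bD=(d+\partial_{\fk u})+D_\Delta(\fk l,\fk t)+(d_{\ub}+h).
\end{gather*}
Grade this space by the degree in $P$ plus the degree in $\ext\fk u$. The three terms of $\bD$ then have degrees $-1$, $0$ and $1$.

Projection to exterior degree zero, followed by $P\otimes\bC_{-\rho(\fk u)}\to\cH_0(P)\to C$, defines a map $f:\cC_{\fk g}(P)\to\cC_{\fk l}(C)$. It kills the images of $\partial_{\fk u}$ and $d_{\ub}$, and it commutes with $d$, $h$ and $D(\fk l,\fk t)$. So it commutes with $\bD$.

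The terms of $P$ have no higher $\fk u$-homology. Hence the map induced by $f$ on the homology of the differentials of degree $-1$ is the projection
\[
\big(\cH_j(X)\otimes S(\fk l,\fk t)\big)^\La\longrightarrow\big(\cH_j(X)_{[\La]}\otimes S(\fk l,\fk t)\big)^\La .
\]
The element of $\fk t$ dual to $\La$ is central in $\fk l$. It acts by zero on $S(\fk l,\fk t)$, and by $\langle w\La,\La\rangle$ on $\cH_j(X)_{[w\La]}$. This number equals $\langle\La,\La\rangle$ only if $w\La=\La$. So the projection is an isomorphism, and Lemma \ref{l:pert}(2) applies.
\end{proof}

\subsection{}
We can now prove the main result. The subscript $\La+\rho$ below denotes a generalized weight space for $\fk h$.

\begin{theorem}\label{t:main}
Let $X$ be an irreducible $(\fk g,K)$-module. The multiplicity of $E_\tau$ in $H_D(X)$ is zero unless $X$ has infinitesimal character $\La=\tau+\rho_{\fk k}$. In that case,
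\[
[H_D(X):E_\tau]=2^{[\dim\fk a/2]}\sum_{\ep}m_\ep(X)=2^{[\dim\fk a/2]}\sum_j\dim H_j(\fk n,X)_{\La+\rho}.
\]
\end{theorem}

\begin{proof}
The first assertion is Theorem \ref{t:hp}. By Lemmas \ref{l:step1} and \ref{l:step2} and Proposition \ref{p:split},
\[
e\,[H_D(X):E_\tau]=\sum_Z\dim H(\cC_{\fk l}(Z)),
\]
where $Z$ runs over the simple summands of all the $\cH_j(X)_{[\La]}$.

The module $S(\fk l,\fk t)$ is a sum of copies of $S_{\fk a}$, one for each weight $\frac12\sum\pm\alpha_i$. By Lemma \ref{l:delta}, $\cC_{\fk l}(Z)=0$ unless $Z$ is some $\delta_\ep$. In that case $\cC_{\fk l}(Z)$ is a single weight space of $Z$ tensored with one copy of $S_{\fk a}$. The operator $D(\fk l,\fk t)$ has no cubic term, as $(\fk l,\fk t)$ is a symmetric pair. Its terms involving root vectors change the weight in $Z$, so they vanish on $\cC_{\fk l}(Z)$. Its remaining terms vanish because $\fk a$ acts on $Z$ by $\La|_{\fk a}=0$. So each $\delta_\ep$ contributes $\dim S_{\fk a}=e\,2^{[\dim\fk a/2]}$. This proves the first equality.

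Since $P$ is a $\fk u$-acyclic resolution of $X$, the space $H_*(\fk n,X)_{\La+\rho}$ is the part of weight $\La+\rho_{\fk l}$ in the $(\fk n\cap\fk l)$-hyperhomology of $\cH_0(P)$. By the Casselman--Osborne lemma, only the summand $C$ contributes. By Proposition \ref{p:split} we get the direct sum of the spaces $H_*(\fk n\cap\fk l,Z)_{\La+\rho_{\fk l}}$, with $Z$ as above. By Lemma \ref{l:delta}, the weight $\La+\rho_{\fk l}$ occurs in $Z\otimes\ext(\fk n\cap\fk l)$ once if $Z$ is some $\delta_\ep$, and does not occur otherwise. This proves the second equality.
\end{proof}

\begin{remark}{\rm
Irreducibility cannot be weakened to having an infinitesimal character. For $SL(2,\bR)$, a nonsplit extension of one limit of discrete series by the other has zero Dirac cohomology. Its $\fk n$-homology is nonzero for one of the two choices of $\fk n$.}
\end{remark}

\subsection{}
We next express the $m_\ep(X)$ through characters. For $\eta\in\{1,-1,0\}^r$, let $z(\eta)$ be the number of zeros in $\eta$. Write $\eta\le\eta'$ if $\eta'$ is obtained from $\eta$ by replacing some entries with zeros.

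Let $Y_\eta$ be the simple $\fk l$-module with infinitesimal character $\La'$ whose $i$-th factor is the lowest weight discrete series, the highest weight discrete series, or the finite dimensional module, according as $\eta_i$ is $1$, $-1$ or $0$. Then $\psi_{\fk l}Y_\eta=\delta_\eta$ if $z(\eta)=0$, and $\psi_{\fk l}Y_\eta=0$ otherwise. Any other simple $(\fk l,T)$-module with infinitesimal character $\La'$ has its weights in a different coset of $\sum\bZ\alpha_i$.

The $3^r$ orbits of $T_\bC$ on $\cB_{\fk l}$ can be labelled $O_\eta$, so that the localization of $Y_\eta$ is the direct image of a line bundle on the smooth variety $\overline{O_\eta}$. The stabilizer of $\fk q$ in $K_\bC$ is the product of $T_\bC$ and a unipotent group acting trivially on $\cB_{\fk l}$. So the orbit $K_\bC O_\eta$ meets $\cB_{\fk l}$ in $O_\eta$, and it carries a unique equivariant connection extending the one given by $Y_\eta$. Let $\gamma_\eta$ be the Langlands parameter formed by this orbit and connection. Let $\gamma$ be the parameter of $X'$.

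Assume now that $G$ is linear. The theorem of Lusztig and Vogan \cite{LV,V2} (see also \cite{ABV,DV} for nonintegral infinitesimal character) says the following. Each parameter $\gamma'$ occurs in the derived restriction of $\cM$ to its orbit in degrees of one parity only. Its total multiplicity is $P_{\gamma',\gamma}(1)$, the value of the Kazhdan--Lusztig--Vogan polynomial.

Let $I(\gamma')$ be the standard module with parameter $\gamma'$. The standard modules of the Langlands classification with infinitesimal character $\La$ are certain of the $\psi I(\gamma')$, and they form a basis of the Grothendieck group. Write $X=\sum M(I,X)\,I$ in this basis. For $\ep\in\{\pm1\}^r$, the module $I_\ep=\psi I(\gamma_\ep)$ is one of the basis elements; it is a tempered limit of fundamental series. The Hecht--Schmid identities give $\psi I(\gamma_\eta)=\sum_{\ep\le\eta}I_\ep$. See \cite{V1,ABV} for these facts.

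\begin{theorem}\label{t:klv}
Let $G$ be linear, and let $X$ be irreducible with infinitesimal character $\La=\tau+\rho_{\fk k}$. Then
\[
[H_D(X):E_\tau]=2^{[\dim\fk a/2]}\sum_{\ep}|M(I_\ep,X)|=2^{[\dim\fk a/2]}\sum_{\eta}(-2)^{z(\eta)}P_{\gamma_\eta,\gamma}(1).
\]
\end{theorem}

\begin{proof}
Put $m'_\eta=\sum_j[\cH_j(X')_{[\La']}:Y_\eta]$. By Lemma \ref{l:trans}, $m_\ep(X)=m'_\ep$.

We restrict $\cM$ to $O_\eta$ by first restricting it to $\cB_{\fk l}$, where it splits by Proposition \ref{p:split}. A summand $Y_{\eta'}$ contributes the connection $\gamma_\eta$ exactly once if $\eta'\ge\eta$, and contributes nothing otherwise. The other simple summands do not contribute $\gamma_\eta$, since $\bigcap\Ker\alpha_i\subset T$ acts on them by a different character. Hence
\[
P_{\gamma_\eta,\gamma}(1)=\sum_{\eta'\ge\eta}m'_{\eta'},\qquad\text{so}\qquad m_\ep(X)=\sum_{\eta\ge\ep}(-1)^{z(\eta)}P_{\gamma_\eta,\gamma}(1).
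\]
Each $\eta$ lies above $2^{z(\eta)}$ sign vectors $\ep$. Summing over $\ep$ and using Theorem \ref{t:main} gives the formula in terms of polynomials.

The same argument shows that $Y_\ep$ occurs in $\cH_j(X')$ for one parity of $j$ only. Thus $m_\ep(X)=|\chi_\ep(X)|$, where $\chi_\ep$ is the additive function
\[
\chi_\ep(Y)=\sum_j(-1)^j[\cH_j(Y)_{[\La]}:\delta_\ep].
\]
In the Grothendieck group, $I(\gamma')$ localizes to the direct image of the connection $\gamma'$. By base change, its derived restriction to $\cB_{\fk l}$ is a shift of the direct image of the restricted connection. By \eqref{e:loc}, applied to this module, and Lemma \ref{l:trans}, $\chi_\ep(\psi I(\gamma'))=0$ unless $\gamma'$ is one of the $\gamma_\eta$. Likewise $\chi_\ep(I_{\ep'})$ is $\pm1$ for $\ep'=\ep$, and $0$ otherwise.

A basis element other than the $I_{\ep'}$ cannot be of the form $\psi I(\gamma_\eta)$, by the Hecht--Schmid identities. So $\chi_\ep$ vanishes on it. We conclude that $\chi_\ep(X)=\pm M(I_\ep,X)$.
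\end{proof}

\section{Dirac cohomology in the cohomologically induced case}\label{s:ind}

\subsection{}
In this section $\fk q=\fk l\oplus\fk u$ is any $\theta$-stable parabolic subalgebra containing $\fk h$, with Levi subgroup $L$. Put $\fk m=\fk l\cap\fk k$, with positive roots inherited from $\fk k$. Let $Z$ be an admissible $(\fk l,L\cap K)$-module with infinitesimal character $\La_Z$. As in \cite{KV}, put
\[
V=\Hom_{U(\fk q)}\big(U(\fk g),Z\otimes\bC_{2\rho(\fk u)}\big)_{L\cap K\text{-finite}},\qquad\cR^j(Z)=\Gamma^jV,
\]
where $\Gamma^j$ are the derived Zuckerman functors. These modules have infinitesimal character $\La_Z+\rho(\fk u)$. We assume that there is an integer $S$ such that
\begin{equation}\label{e:van}
\cR^j(Z)=0\quad\text{for }j\ne S.
\end{equation}
This holds with $S=\dim(\fk u\cap\fk k)$ in the weakly good range. It also holds in the weakly fair range if $Z$ is a unitary character or, more generally, is weakly unipotent \cite{V3,KV}.

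Fix $\tau$ with $\|\tau+\rho_{\fk k}\|^2=\langle\La_Z+\rho(\fk u),\La_Z+\rho(\fk u)\rangle$, and consider
\[
A=\Hom_{\fk m}\big(S(\fk k,\fk m)\otimes E_\tau,\ S(\fk k,\fk m)\otimes S(\fk g,\fk k)\otimes V\big).
\]
Define
\[
\bD\phi=D(\fk g,\fk m)\circ\phi-(-1)^{|\phi|}\phi\circ D(\fk k,\fk m).
\]
Then $\bD^2\phi=D(\fk g,\fk m)^2\phi-\phi D(\fk k,\fk m)^2$, which is zero by (D1). We compute the cohomology of $A$ in two ways.

\begin{lemma}\label{l:A1}
$\dim H(A)=e\,[H_D(\cR^S(Z)):E_\tau]$.
\end{lemma}

\begin{proof}
Let $\fk r$ be the orthogonal complement of $\fk m$ in $\fk k$, with orthonormal basis $Z_a$ and cubic element $v$. Since $\dim\fk r$ is even, $\operatorname{End}S(\fk k,\fk m)=C(\fk r)$. So
\[
A=\big(C(\fk r)\otimes N\big)^{\fk m},\qquad N=\Hom(E_\tau,S(\fk g,\fk k)\otimes V).
\]
By (D2), for $c\in C(\fk r)$ and $f\in N$,
\begin{align*}
\bD(c\otimes f)={}&\sum_a\big(Z_ac\otimes\Delta(Z_a)f-(-1)^{|c|}cZ_a\otimes fZ_a\big)\\
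&+\big(vc-(-1)^{|c|}cv\big)\otimes f+(-1)^{|c|}c\otimes Df .
\end{align*}
Identify $C(\fk r)$ with $\ext\fk r\cong\ext\fk r^*$. The last term has degree $0$, and the other terms have components of odd degree at most $1$. The supercommutator with $v$ is a derivation, and
\[
vZ_k+Z_kv=-\sum_{a<b}B([Z_a,Z_b],Z_k)Z_aZ_b .
\]
It follows that the component of $\bD$ of degree $1$ is the differential for the relative Lie algebra cohomology $H^*(\fk k,\fk m;N)$. (This Clifford form of the differential is familiar from \cite{AM}.)

By the standard description of Zuckerman functors \cite[Chapter 6]{W},
\[
H^j(\fk k,\fk m;N)=\Hom_{\fk k}\big(E_\tau,S(\fk g,\fk k)\otimes\cR^j(Z)\big).
\]
Moreover, the action map $\fk g\otimes\Gamma^jV\to\Gamma^jV$ is obtained by applying $\Gamma^j$ to $\fk g\otimes V\to V$. So the operator induced by $f\mapsto Df$ is the Dirac operator of $\cR^j(Z)$. The result follows from \eqref{e:van} and Lemma \ref{l:pert}(1), applied with the negative of the exterior degree.
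\end{proof}

\begin{lemma}\label{l:A2}
With $w$ running over the same set as in {\rm(D4)},
\[
\dim H(A)=e\sum_w\big[H_D(Z):E^{\fk m}_{w(\tau+\rho_{\fk k})-\rho_{\fk m}-\rho(\fk u)}\big].
\]
\end{lemma}

\begin{proof}
Decompose $S(\fk k,\fk m)\otimes E_\tau$ into eigenspaces of $D(\fk k,\fk m)^2$. This decomposes $A$ into subcomplexes. On the subcomplex for the eigenvalue $\kappa$, the anticommutator of $\bD$ and $\phi\mapsto(-1)^{|\phi|}\phi\circ D(\fk k,\fk m)$ is $2\kappa$. So only $\kappa=0$ contributes. By (D4), we are left with the sum over $w$ of the complexes
\[
\Hom_{\fk m}\big(E^{\fk m}_{w(\tau+\rho_{\fk k})-\rho_{\fk m}},\ V\otimes\ext\fk u\otimes\bC_{-\rho(\fk u)}\otimes S(\fk l,\fk m)\big).
\]
Their differential is $D(\fk g,\fk m)=d_{\ub}+D_\Delta(\fk l,\fk m)+\partial_{\fk u}$.

As a $\ub$-module, $V$ is the graded dual of $U(\ub)$ tensored with $Z\otimes\bC_{2\rho(\fk u)}$. So its $\ub$-cohomology is $Z\otimes\bC_{2\rho(\fk u)}$, in degree $0$. We apply Lemma \ref{l:pert}(1) with the negative of the degree in $\ext\fk u$. It leaves the cohomology of $D(\fk l,\fk m)$ on
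\[
\Hom_{\fk m}\big(E^{\fk m}_{w(\tau+\rho_{\fk k})-\rho_{\fk m}},\ Z\otimes\bC_{\rho(\fk u)}\otimes S(\fk l,\fk m)\big).
\]
The character $\rho(\fk u)$ vanishes on $\fk l\cap\fk s$, so this is the Dirac operator of $Z$. The factor $e$ is the same for $L$ as for $G$, because $\fk h$ is fundamental in both.
\end{proof}

\subsection{}
If $\mu$ is regular for $\fk k$, let $E\{\mu\}=E_{w\mu-\rho_{\fk k}}$, where $w\in W_{\fk k}$ makes $\mu$ dominant. If $\mu$ is singular for $\fk k$, let $E\{\mu\}=0$. No sign is attached to $E\{\mu\}$.

\begin{theorem}\label{t:ind}
Assume \eqref{e:van}. Then
\[
H_D(\cR^S(Z))=\bigoplus_\nu\,[H_D(Z):E^{\fk m}_\nu]\ E\{\nu+\rho_{\fk m}+\rho(\fk u)\}.
\]
\end{theorem}

\begin{proof}
If $\tau$ satisfies the norm condition above, Lemmas \ref{l:A1} and \ref{l:A2} show that $E_\tau$ has the same multiplicity on both sides. For any other $\tau$, (D1) for $\fk g$ and for $\fk l$ shows that $E_\tau$ occurs on neither side.
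\end{proof}

Let $\rho_{\fk l}$ be the half sum of a $\theta$-stable positive system for $\fk l$ compatible with that of $\fk m$. Let $W^1_{\fk l}$ be the set of $\sigma\in W(\fk l,\fk t)$ for which $\sigma\rho_{\fk l}$ is dominant for $\fk m$.

\begin{corollary}\label{c:aq}
Let $\lambda\in\fk t^*$ define a character of $L$ satisfying \eqref{e:van}, for instance a weakly fair one, and write $A_{\fk q}(\lambda)=\cR^S(\bC_\lambda)$. Then
\[
H_D(A_{\fk q}(\lambda))=2^{[\dim\fk a/2]}\bigoplus_{\sigma\in W^1_{\fk l}}E\{\lambda+\rho(\fk u)+\sigma\rho_{\fk l}\}.
\]
\end{corollary}

\begin{proof}
The Dirac operator of $\bC_\lambda$ is zero. The spin module of $\fk l\cap\fk s$ is $2^{[\dim\fk a/2]}\bigoplus_\sigma E^{\fk m}_{\sigma\rho_{\fk l}-\rho_{\fk m}}$ by \cite[Lemma 9.3.2]{W}.
\end{proof}

\begin{remark}{\rm
In equal rank, the index formula \cite[Theorem 4.3]{DW1} has the same terms with signs. The corollary says that all of them survive in cohomology. For the fair module of split $F_4$ considered in \cite{DW1,DDY}, exactly two terms are nonzero and they give the same $\Kt$-type. This type has multiplicity two in $H_D$, although the index vanishes.}
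\end{remark}

\section{Dirac cohomology in the $U(p,q)$ and $Sp(2n,\bR)$ cases}

\subsection{}
Let $G=U(p,q)$ and $L=U(p_1,q_1)\times\dots\times U(p_t,q_t)$. The coordinates of $\lambda+\rho(\fk u)+\rho_{\fk l}$ in the $i$-th factor form a segment $S_i$, that is, a set of $p_i+q_i$ consecutive elements of $\frac{p+q-1}{2}+\bZ$. The weakly fair condition says that the midpoints of $S_1,\dots,S_t$ are weakly decreasing.

Write $\tau+\rho_{\fk k}=(A\,|\,B)$, where $A$ and $B$ are sets with $p$ and $q$ elements. By Theorem \ref{t:hp}, we may assume that $A$ and $B$ together list the elements of $S_1,\dots,S_t$, with the same repetitions. In particular, no number lies in three segments. Let $n_{ij}=|S_i\cap S_j|$, and let $c_i$ be the number of elements of $A\cap S_i$ which lie in no other segment. Consider the system
\begin{equation}\label{e:sys}
\sum_{j>i}a_{ij}+\sum_{j<i}(n_{ji}-a_{ji})=p_i-c_i,\qquad i=1,\dots,t,
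\end{equation}
in integers $0\le a_{ij}\le n_{ij}$, $i<j$.

\begin{theorem}\label{t:upq}
Assume that $\lambda$ is weakly fair, or more generally that \eqref{e:van} holds. The system \eqref{e:sys} has at most one solution. If it has none, $E_\tau$ does not occur in $H_D(A_{\fk q}(\lambda))$. Otherwise
\[
[H_D(A_{\fk q}(\lambda)):E_\tau]=\prod_{i<j}\binom{n_{ij}}{a_{ij}}.
\]
\end{theorem}

\begin{proof}
By Corollary \ref{c:aq}, the multiplicity is the number of ways to write $S_i=A_i\sqcup B_i$, with $|A_i|=p_i$, so that $A=\bigsqcup A_i$ and $B=\bigsqcup B_i$. There is no choice for a number lying in one segment only. A number in $S_i\cap S_j$, $i<j$, must go either to $A_i$ and $B_j$, or to $B_i$ and $A_j$. If $a_{ij}$ of these numbers go to $A_i$, the conditions $|A_i|=p_i$ become \eqref{e:sys}. So each solution accounts for $\prod\binom{n_{ij}}{a_{ij}}$ choices.

Join $i$ and $j$ by an edge when $n_{ij}>0$. In any subfamily of the segments, take one whose largest element is smallest. Every member of the subfamily which meets it contains that element, so it meets at most one other member. Hence the graph is a forest. The equation at a leaf determines the unknown on its edge, and removing leaves one at a time shows that the solution is unique.
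\end{proof}

If $t=2$ and $S_2\subset S_1$, then $n_{12}=p_2+q_2$ and $a_{12}=q_2$. The multiplicity is then $\binom{p_2+q_2}{p_2}$, as found in \cite[Theorem 5.3]{BP}.

\subsection{}
Let $G=Sp(2n,\bR)$ and $L=U(p_1,q_1)\times\dots\times U(p_t,q_t)\times Sp(2m,\bR)$. Here $\fk q$ is defined by an element of $\fk t$ with $p_i$ coordinates equal to $x_i$, $q_i$ coordinates equal to $-x_i$, and $m$ coordinates equal to zero, where $x_1>\dots>x_t>0$. Let $Z=\bC_\lambda\otimes\pi$, where $\lambda$ is a unitary character of the first $t$ factors and $\pi$ is an irreducible module for the last one. Let $S_i$ be the segment formed by the coordinates of $\lambda+\rho(\fk u)+\rho_{\fk l}$ in the factor $\fk{gl}(p_i+q_i)$. Put $\rho_m=(\frac{m-1}{2},\dots,-\frac{m-1}{2})$.

\begin{theorem}\label{t:sp}
Assume that $\pi$ is weakly unipotent and $Z$ is weakly fair, or more generally that \eqref{e:van} holds. Then
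\[
H_D(\cR^S(Z))=\bigoplus\,[H_D(\pi):E_\nu]\ E\{(A_1,\dots,A_t,\ \nu+\rho_m,\ -B_t,\dots,-B_1)\}.
\]
The sum is over all $\nu$ and all decompositions $S_i=A_i\sqcup B_i$ with $|A_i|=p_i$. A term is zero if two of its $n$ coordinates are equal.
\end{theorem}

\begin{proof}
The Dirac operators of the first $t$ factors act by zero. So $H_D(Z)$ is the tensor product of $\bC_\lambda$, the spin modules of these factors, and $H_D(\pi)$. The constituents of the $i$-th spin module correspond to the decompositions $S_i=A_i\sqcup B_i$. The last $q_i$ coordinates of $\fk{gl}(p_i+q_i)$ are the negatives of standard coordinates of $\fk{sp}(2n)$, and $\rho(\fk u)$ vanishes on $\fk{sp}(2m)$. Now apply Theorem \ref{t:ind}.
\end{proof}

For the unipotent representations $\pi$ studied in \cite{BP}, the numbers $[H_D(\pi):E_\nu]$ are the binomial coefficients listed in Section 3 of that paper. Theorem \ref{t:sp} is then a closed formula for the Dirac cohomology of the unitary representations of $Sp(2n,\bR)$ whose index was computed in \cite{DW2}.

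\end{document}
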